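# The Yang–Mills Plateau problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ and every compact structure group, we prove that the Yang–Mills energy on the $n$-ball has a minimizer with prescribed boundary connection. In the interior, minimizers are smooth outside a closed $(n-5)$-rectifiable set of locally finite measure, and their curvature lies locally in weak $L^{5/2}$. We also prove the Coulomb gauge theorem for weak connections, and $\varepsilon$-regularity for stationary ones, in all dimensions. This regularity theory was previously available only up to dimension five. The main tool is Tao and Tian's method of averaging radial gauges.

## 1. Introduction

### Setting

Let $G\subset U(N)$ be a compact Lie group with Lie algebra $\mathfrak g$. Matrices carry the Hilbert–Schmidt norm, and $|F|^2=\sum_{i,j}|F_{ij}|^2$. For $\Omega\subset\mathbb R^n$ open, the space of *weak connections* is
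$$\mathcal A(\Omega)=\{A\in L^2(\Omega,\Lambda^1\otimes\mathfrak g):\ F_A:=dA+A\wedge A\in L^2\},$$
where $dA$ is taken in the sense of distributions. We define $\mathcal A(S^{n-1})$ in the same way. The energy of $A$ is $\int|F_A|^2$. A *gauge* $g\in W^{1,2}(\Omega,G)$ acts by $A^g=g^{-1}dg+g^{-1}Ag$.

A point is *regular* if $A$ is smooth in some gauge on a neighbourhood of it. The remaining points form the relatively closed set $\operatorname{Sing}A$.

We call $A$ *minimizing* in $\Omega$ if $\int|F_A|^2\le\int|F_{A'}|^2$ whenever $A'\in\mathcal A(\Omega)$ and $A'-A$ has compact support. We call $A$ *stationary Yang–Mills* if
$$\int\langle F_A,\ da+A\wedge a+a\wedge A\rangle=0,\tag{1.1}$$
$$\int|F_A|^2\operatorname{div}X=4\sum_{i,j}\int\langle\iota_{e_i}F_A,\iota_{e_j}F_A\rangle\,\partial_iX^j\tag{1.2}$$
for all smooth compactly supported $\mathfrak g$-valued 1-forms $a$ and vector fields $X$.

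A connection $A\in\mathcal A(B_1)$ has *boundary value* $\eta\in\mathcal A(S^{n-1})$ if
$$\int_{B_1}(dA\wedge\varphi-A\wedge d\varphi)=\int_{S^{n-1}}\eta\wedge\varphi\quad\text{for all smooth $(n-2)$-forms $\varphi$ on }\mathbb R^n.\tag{1.3}$$
For $n\ge5$, every smooth connection on any principal $G$-bundle over $S^{n-1}$ gives such an $\eta$. Indeed, in the radial gauge from a point, its form grows at most like the inverse distance to the antipode.

The *Yang–Mills Plateau problem* asks for the existence and regularity of energy minimizers with given boundary value.

### Previous results

In dimension four, the theory rests on Uhlenbeck's Coulomb gauges [Uh]; see Sedlacek [Se] and Marini [Ma].

In higher dimensions, $\varepsilon$-regularity was known under additional hypotheses. Nakajima [Na] and Tian [Ti] treated smooth connections. Tao and Tian [TT] treated stationary connections already smooth outside a closed set of finite $\mathcal H^{n-4}$ measure. Meyer and Rivière [MR] treated stationary $W^{1,2}\cap L^4$ connections satisfying an approximability hypothesis. None of these hypotheses is available a priori for a minimizer.

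Petrache and Rivière [PR1] formulated the Plateau problem for those $A\in\mathcal A$ whose generic four-dimensional slices are locally $W^{1,2}$ in some gauge. For $n=5$ they obtained minimizers with isolated singularities. Caniato and Rivière [CR], who also repair an estimate in [PR1], proved the Coulomb gauge theorem and stationary $\varepsilon$-regularity for weak connections, again for $n=5$. For general $n$, the preprint [PR2] gives approximation and compactness results, the latter for a pseudo-distance defined by slicing, and leaves regularity to later work. To my knowledge, no partial regularity theorem for minimizers was known for any $n\ge6$.

### New results

**Theorem 1 (Plateau problem).** *Let $n\ge5$.*

*(a) For every $\eta\in\mathcal A(S^{n-1})$, the energy attains its minimum among the $A\in\mathcal A(B_1)$ with boundary value $\eta$. Every such minimizer is minimizing in $B_1$.*

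*(b) If $A$ is minimizing in $\Omega$, then $\operatorname{Sing}A$ is $(n-5)$-rectifiable and has locally finite $\mathcal H^{n-5}$ measure. If $\Omega=B_{16}$ and $\int|F_A|^2\le\Lambda$, then for $0<r<1$*
$$\big|\{x\in B_1:\ \operatorname{dist}(x,\operatorname{Sing}A)<r\ \text{ or }\ |F_A(x)|>r^{-2}\}\big|\le C(n,G,\Lambda)\,r^5.\tag{1.4}$$
*In particular $F_A\in L^{5/2,\infty}_{\rm loc}$.*

The exponents are sharp (Remark 11). For the next results, write
$$\theta(x,r)=r^{4-n}\int_{B_r(x)}|F_A|^2,\qquad [f]_U=\sup_{x\in\mathbb R^n,\ r>0}r^{4-n}\int_{B_r(x)\cap U}|f|.$$

**Theorem 2 ($\varepsilon$-regularity).** *Let $n\ge4$. There are $\varepsilon_0,\kappa,C>0$, depending only on $n$ and $G$, with the following property. If $A\in\mathcal A(B_r(x))$ is stationary Yang–Mills and $\theta(x,r)\le\varepsilon_0$, then $A$ is smooth in some gauge on $B_{\kappa r}(x)$, and*
$$r^4\sup_{B_{\kappa r}(x)}|F_A|^2\le C\theta(x,r).$$
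*Consequently $\mathcal H^{n-4}(\operatorname{Sing}A)=0$ for every stationary Yang–Mills $A\in\mathcal A(\Omega)$.*

**Theorem 3 (Coulomb gauges).** *Let $n\ge4$. There are $\varepsilon_1,C>0$, depending only on $n$ and $G$, with the following property. If $Q$ is an open cube, $A\in\mathcal A(Q)$ and $[|F_A|^2]_Q\le\varepsilon_1$, then some $g\in W^{1,2}(Q,G)$ satisfies*
$$d^*A^g=0,\qquad \big[|\nabla A^g|^2+|A^g|^4\big]_Q\le C\big[|F_A|^2\big]_Q.\tag{1.5}$$

**Theorem 4 (weak closure).** *Suppose $A_k\in\mathcal A(\Omega)$, $A_k\rightharpoonup A$ in $L^2$, and $\sup_k\|F_{A_k}\|_{L^2}<\infty$. Then $A\in\mathcal A(\Omega)$ and $F_{A_k}\rightharpoonup F_A$ in $L^2$.*

For connections bounded in $L^p$ with $p>2$, weak continuity of curvature follows from the div–curl lemma; see [CG]. Theorem 4 is the endpoint case.

We impose no condition on slices. That condition turns out to be automatic, so $\mathcal A$ is exactly the Petrache–Rivière class (Corollary 7). We work on Euclidean domains and do not address regularity at the boundary.

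### Method

Tao and Tian construct gauges by averaging over the centre of a radial gauge. They keep averages inside $G$ by an equivariant projection. We use these two devices separately.

The first gives an estimate that holds in $L^1$ as well as in $L^2$. Ordinary mollification converges in $L^1$ at the level of curvature, so the estimate extends to all of $\mathcal A$ (Lemma 6). This gives existence of minimizers.

The second turns the resulting local gauges, at one scale, into a smooth bundle with a smooth connection. The energy density of this connection is bounded by local averages of $|F_A|^2$. This gives Theorems 2 and 3.

Finally, an explicit competitor excludes concentration of energy in codimension four.

## 2. Preliminaries

Constants $C$ depend only on $n$ and $G$ unless stated otherwise.

If $A\in\mathcal A$, then $dA=F_A-A\wedge A\in L^1$. For matrix-valued $u,v\in W^{1,2}\cap L^\infty$, mollification and dominated convergence give
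$$d(uAv)=du\wedge Av+u\,dA\,v-uA\wedge dv,\qquad d(u\,dv)=du\wedge dv.$$
Hence gauges preserve $\mathcal A$, and $F_{A^g}=g^{-1}F_Ag$. We often use the identity
$$dg=gA^g-Ag.\tag{2.1}$$
It shows that a gauge relating two smooth connections is smooth. Thus, on its regular set, $A$ defines a smooth connection on a smooth bundle.

Equation (1.1) extends by mollification to compactly supported $a\in W^{1,2}\cap L^\infty$, so it is gauge invariant. So are (1.2) and minimality. All three properties pass to open subsets.

A minimizing connection is stationary Yang–Mills. To see this, differentiate the energy along $A+ta$ and along the pullbacks of $A$ by the flow of $X$. Both families lie in $\mathcal A$.

We use the following published results.

**(P) Monotonicity** [Pr]; see also [Ti]. If $A\in\mathcal A(B_R(x))$ satisfies (1.2), then for $0<r<R$,
$$\theta(x,R)-\theta(x,r)=4\int_{B_R(x)\setminus B_r(x)}|w-x|^{2-n}\,|\iota_{w-x}F_A(w)|^2\,dw.$$

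**(U) Coulomb gauges for smooth connections** [TT, Theorem 4.6 and Corollary 3.4]; see also [MR]. Theorem 3 holds when $A$ is smooth on $\overline Q$, with a gauge $g$ that is smooth in $Q$.

**(N) Curvature estimate** [Na], [Ti]. If $A$ is a smooth Yang–Mills connection on $B_r(x)$ and $\theta(x,r)$ is below a constant depending on $n$ and $G$, then $r^4\sup_{B_{r/4}(x)}|F_A|^2\le C\theta(x,r)$.

**(A) Adams' inequality** [Ad]. For $n\ge4$, the Newtonian potential $v$ of $f$ satisfies
$$[|v|^4]_{\mathbb R^n}^{1/4}\le C\,[|f|^{4/3}]_{\mathbb R^n}^{3/4}.$$

The last result is Wang's version for connections of the Naber–Valtorta theorem [NV]. It involves a fixed constant $\tau(n)>0$.

**Definition 5.** A connection is *$(k,\delta)$-symmetric in $B_s(x)$* if there are $x_0,\dots,x_k\in B_{s/2}(x)$ such that:

- each $x_i$ with $i\ge1$ has distance at least $\tau(n)s$ from the affine span of $x_0,\dots,x_{i-1}$;
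- the affine span of all the $x_i$ meets $B_{s/10}(x)$;
- $\theta(x_i,2s)-\theta(x_i,2\delta s)\le\delta$ for every $i$.

Let $S^k_{\delta,r}$ be the set of $x\in B_1$ such that the connection is not $(k+1,\delta)$-symmetric in $B_s(x)$ for any $s\in[r,1]$. Put $S^k_\delta=\bigcap_{r>0}S^k_{\delta,r}$.

**(W) Quantitative stratification** [Wa]. Suppose $A\in\mathcal A(B_{16})$ satisfies (1.2) and has energy at most $\Lambda$. Then $S^k_\delta$ is $k$-rectifiable, and for $0<r<1$,
$$|S^k_{\delta,r}|\le C(n,\Lambda,\delta)\,r^{n-k},\qquad\mathcal H^k(S^k_\delta)\le C(n,\Lambda,\delta).$$
This result assumes no further regularity of $A$.

## 3. A nonabelian Poincaré lemma

Let $U$ be a bounded convex open set of diameter $D$. For $z,x\in U$ set
$$Tf(z,x)=D\int_0^1f((1-t)z+tx)\,dt.$$
For $p=1,2$ we have
$$\|Tf\|_{L^p(U\times U)}^p\le2^nD^p|U|\,\|f\|_{L^p(U)}^p.\tag{3.1}$$
To see this, apply Jensen's inequality in $t$. Then integrate first in $x$ when $t\ge\frac12$, and first in $z$ when $t<\frac12$.

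Let $\Gamma$ be a smooth connection on $U$, and let $g$ be its radial gauge centred at $z$. Thus $g(z)=1$ and $\iota_{x-z}\Gamma^g(x)=0$. Cartan's formula gives
$$\Gamma^g(x)=\int_0^1t\,\iota_{x-z}F_{\Gamma^g}((1-t)z+tx)\,dt,$$
and therefore
$$|\Gamma^g(x)|\le T|F_\Gamma|(z,x).\tag{3.2}$$

**Lemma 6.** *For every $A\in\mathcal A(U)$ there is $g\in W^{1,2}(U,G)$ with*
$$\|A^g\|_{L^2(U)}\le2^{n/2}D\,\|F_A\|_{L^2(U)}.$$

*Proof.* Dilating about a point of $U$ and mollifying, choose $\Gamma_k$ smooth on $\overline U$ with $\Gamma_k\to A$ in $L^2$ and $d\Gamma_k\to dA$ in $L^1$. Then $F_{\Gamma_k}\to F_A$ in $L^1$.

By (3.1) with $p=1$, a subsequence satisfies
$$T|F_{\Gamma_k}|(z,\cdot)\to T|F_A|(z,\cdot)\quad\text{in }L^1(U)$$
for almost every $z$. By (3.1) with $p=2$, we can choose such a $z$ for which $f=T|F_A|(z,\cdot)$ satisfies $\|f\|_{L^2}\le2^{n/2}D\|F_A\|_{L^2}$.

Let $g_k$ be the radial gauge of $\Gamma_k$ centred at $z$. By (3.2),
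$$|dg_k+\Gamma_kg_k|\le T|F_{\Gamma_k}|(z,\cdot).$$
So $g_k$ is bounded in $W^{1,1}$, and a subsequence converges almost everywhere to some $g:U\to G$. Then $dg_k+\Gamma_kg_k\to dg+Ag$ as distributions. For every test form $\varphi$,
$$|\langle dg+Ag,\varphi\rangle|\le\int f|\varphi|\le\|f\|_{L^2}\|\varphi\|_{L^2}.$$
Hence $dg+Ag\in L^2$, with norm at most $\|f\|_{L^2}$. It follows that $g\in W^{1,2}$. Since $|A^g|=|dg+Ag|$, the lemma is proved. ∎

## 4. Weak closure and existence

**Proof of Theorem 4.** Any subsequence has a further subsequence along which
$$(|A_k|^2+|F_{A_k}|^2)\,dx\rightharpoonup\mu,\qquad A_k\wedge A_k-A\wedge A\rightharpoonup\nu$$
as finite measures on $\Omega$. It suffices to show that $\nu=0$, for then $F_{A_k}\to F_A$ as distributions.

Let $U\Subset\Omega$ be a ball of radius $r\le1$, and let $g_k$ be the gauges of Lemma 6 on $U$. Put
$$\omega_k=-dg_k\,g_k^{-1},\qquad a_k=A_k-\omega_k=g_kA_k^{g_k}g_k^{-1}.$$
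Then $\limsup\|a_k\|_{L^2(U)}\le Cr\mu(\overline U)^{1/2}$. In particular $g_k$ is bounded in $W^{1,2}(U)$, so along a subsequence $g_k\to g$ weakly in $W^{1,2}$ and almost everywhere. Therefore $\omega_k\rightharpoonup\omega=-dg\,g^{-1}$ and $a_k\rightharpoonup a=A-\omega$ in $L^2$.

Both $\omega_k$ and $\omega$ are gauge transforms of $0$, so they are flat. Hence, as distributions,
$$\omega_k\wedge\omega_k=-d\omega_k\longrightarrow-d\omega=\omega\wedge\omega.$$
Moreover,
$$A_k\wedge A_k-\omega_k\wedge\omega_k=a_k\wedge A_k+\omega_k\wedge a_k$$
has $L^1(U)$ norm at most $Cr\mu(\overline U)+o(1)$. By weak lower semicontinuity of the $L^2$ norms of the factors, $A\wedge A-\omega\wedge\omega$ has $L^1(U)$ norm at most $Cr\mu(\overline U)$. Thus $|\nu|(U)\le Cr\mu(\overline U)$.

Cover a compact set $K\subset\Omega$ by balls of radius $r$ whose closures have bounded overlap. We obtain $|\nu|(K)\le Cr\mu(\Omega)$. Letting $r\to0$ gives $\nu=0$. ∎

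**Proof of Theorem 1(a).** Let $p(x)=x/|x|$ and $A_0=p^*\eta$. Approximate $\eta$ in $L^2$ by smooth forms whose differentials converge in $L^1$. This shows that $F_{A_0}=p^*F_\eta$ on $B_2$ and that $A_0$ satisfies (1.3). Since $n\ge5$, we have $A_0\in\mathcal A(B_2)$.

Subtract the identities (1.3) for $A$ and $A_0$. We see that $A\in\mathcal A(B_1)$ has boundary value $\eta$ exactly when its extension by $A_0$ lies in $\mathcal A(B_2)$. So we must minimize over the $A\in\mathcal A(B_2)$ that equal $A_0$ on $R=B_2\setminus\overline{B_1}$.

Let $A_k$ be a minimizing sequence. By Lemma 6 there are gauges $g_k$ on $B_2$ with $A_k^{g_k}$ bounded in $L^2$. By (2.1), $g_k$ is bounded in $W^{1,2}(R)$. Choose $\rho_k\in(1,2)$ so that the traces of $g_k$ on $\partial B_{\rho_k}$ are bounded in $W^{1,2}$. Define
$$h_k(x)=\begin{cases}g_k(x),&1<|x|<2,\\ g_k(x/|x|^2),&1/\rho_k<|x|\le1,\\ g_k(\rho_kx/|x|),&|x|\le1/\rho_k.\end{cases}$$
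Then $h_k$ is bounded in $W^{1,2}(B_2,G)$.

The connections $(A_k^{g_k})^{h_k^{-1}}$ equal $A_0$ on $R$, are bounded in $L^2$, and have the same energies as $A_k$. By Theorem 4, a weak subsequential limit is a minimizer. It is minimizing in $B_1$ because compactly supported changes preserve the boundary value. ∎

## 5. Coulomb gauges

**Proof of Theorem 3.** By scaling, take $Q=(-1,1)^n$. Write $F=F_A$, extended by zero, and $Q(x,\rho)=x+(-\rho,\rho)^n$.

Fix a small $r>0$. Let $x_i$ run over the points of $r\mathbb Z^n$ with $Q(x_i,3r)\subset Q$, and put $U_i^t=Q(x_i,tr)$. Define $\sigma\ge0$ by
$$\sigma(x)^2=r^{4-n}\int_{Q(x,5r)}|F|^2.$$
The function $r^{-4}\sigma^2$ is a fixed multiple of an average of translates of $|F|^2$. Consequently
$$\sigma^2\le C\varepsilon_1,\qquad\int\sigma^2\le Cr^4\|F\|_{L^2}^2,\qquad[r^{-4}\sigma^2]_{\mathbb R^n}\le C[|F|^2]_Q.\tag{5.1}$$

**Step 1: a constant approximate cocycle.** Lemma 6 gives gauges $g_i$ on $U_i^3$ such that $A_i=A^{g_i}$ satisfies
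$$\int_{U_i^3}|A_i|^2\le Cr^2\int_{U_i^3}|F|^2.\tag{5.2}$$

Suppose $U_i^2\cap U_j^2\ne\emptyset$. Then $U_i^3\cap U_j^3$ is a box with sides between $2r$ and $6r$. On this box, $g_{ij}=g_i^{-1}g_j$ satisfies $dg_{ij}=g_{ij}A_j-A_ig_{ij}$.

Let $c_{ij}$ be a point of $G$ nearest to the mean $\bar g_{ij}$ over the box. Then $|g_{ij}-c_{ij}|\le2|g_{ij}-\bar g_{ij}|$, so Poincaré's inequality gives
$$\int_{U_i^3\cap U_j^3}|g_{ij}-c_{ij}|^2\le Cr^4\int_{U_i^3\cup U_j^3}|F|^2.\tag{5.3}$$
We may take $c_{ii}=1$ and $c_{ji}=c_{ij}^{-1}$.

If $x\in U_i^2\cap U_j^2\cap U_k^2$, then each of $U_i^3,U_j^3,U_k^3$ contains $Q(x,r)$ and lies in $Q(x,5r)$. Average the identity $g_{ij}g_{jk}=g_{ik}$ over $Q(x,r)$ and use (5.3). This gives
$$|c_{ij}c_{jk}-c_{ik}|\le C\sigma(x).\tag{5.4}$$

**Step 2: an exact smooth cocycle.** Colour each index $i$ by the class of $x_i/r$ modulo $4\mathbb Z^n$. Number the colours $1,\dots,L$, where $L=4^n$. Distinct cubes $U_i^2$ of one colour are disjoint. Put $t_\ell=2-\ell/L$.

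By induction on $\ell$, we construct smooth maps $h_{ij}:U_i^{t_\ell}\cap U_j^{t_\ell}\to G$, for indices of colour at most $\ell$, such that pointwise
$$h_{ij}h_{jk}=h_{ik},\qquad|h_{ij}-c_{ij}|+r|\nabla h_{ij}|+r^2|\nabla^2h_{ij}|\le C_\ell\,\sigma.\tag{5.5}$$

For $\ell=1$, take $h_{ii}=1$. For $\ell>1$, call an index *old* if its colour is less than $\ell$, and *new* if its colour is $\ell$.

For old $k$, choose cutoffs $\chi_k\in C_c^\infty(U_k^{t_{\ell-1}},[0,1])$ equal to $1$ on $U_k^{t_\ell}$, with $|\nabla^q\chi_k|\le Cr^{-q}$ for $q\le2$. On $\bigcup_{k\text{ old}}U_k^{t_\ell}$, the functions $\psi_k=\chi_k/\sum_{k'\text{ old}}\chi_{k'}$ sum to one and obey the same bounds.

Let $\pi$ be the nearest-point projection onto $G$ from a small tubular neighbourhood in the space of matrices. It is smooth, and $\pi(gX)=g\pi(X)$ for $g\in G$. For $i$ old and $j$ new, define on $U_i^{t_\ell}\cap U_j^{t_\ell}$
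$$h_{ij}=\pi\Big(\sum_{k\text{ old}}\psi_k\,h_{ik}\,c_{kj}\Big),\qquad h_{ji}=h_{ij}^{-1}.$$
Set $h_{jj}=1$, and restrict the old maps to the smaller cubes.

The argument of $\pi$ equals
$$c_{ij}+\sum_k\psi_k\,(h_{ik}c_{kj}-c_{ij}).$$
Near a point $x$, only indices $k$ with $x\in U_k^{t_{\ell-1}}$ contribute. By (5.4) and the induction hypothesis, the last sum and its derivatives of order $q\le2$ are bounded by $Cr^{-q}\sigma$. So for small $\varepsilon_1$, the map $h_{ij}$ is well defined and satisfies the estimate in (5.5).

For old $i,i'$, equivariance of $\pi$ gives $h_{i'i}h_{ij}=h_{i'j}$. No point lies in two new cubes, so all the cocycle identities follow. This completes the induction.

There are only $L$ steps, so the constants and the required smallness of $\varepsilon_1$ are independent of $r$. We now have (5.5) for all the cubes $U_i^1$.

**Step 3: a smooth connection.** Choose $\phi_i\in C_c^\infty(U_i^1,[0,1])$ with $|d\phi_i|\le C/r$ and $\sum_i\phi_i=1$ on $(1-4r)Q$. On $U_i^1\cap(1-4r)Q$ put
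$$\Gamma_i=\sum_k\phi_k\,h_{ki}^{-1}dh_{ki}.$$
By (5.5),
$$\Gamma_j=\Gamma_i^{h_{ij}},\qquad|\Gamma_i|\le C\sigma/r,\qquad|F_{\Gamma_i}|\le C\sigma/r^2.\tag{5.6}$$

The bundle defined by the $h_{ij}$ over the cube $(1-4r)Q$ is trivial. So there are smooth $G$-valued maps $s_i$ with $s_i=h_{ij}s_j$. The forms $\Gamma_i^{s_i}$ agree on overlaps and define a smooth connection form $\Gamma$.

Let $Q_r=(1-5r)Q$. By (5.1) and (5.6), $[|F_\Gamma|^2]_{Q_r}\le C[|F|^2]_Q$. For small $\varepsilon_1$ we can apply (U) on $Q_r$. Multiplying all the $s_i$ on the right by the resulting gauge, we arrange that
$$d^*\Gamma=0,\qquad\big[|\nabla\Gamma|^2+|\Gamma|^4\big]_{Q_r}\le C[|F|^2]_Q.\tag{5.7}$$

**Step 4: comparison with $A$.** On $Q_r$, put $u_i=g_is_i$ and $u=\sum_i\phi_iu_i$. Then $|u|\le\sqrt N$, and
$$du_i+Au_i-u_i\Gamma=g_i(A_i-\Gamma_i)s_i,\qquad u_j-u_i=g_i(g_{ij}-h_{ij})s_j.$$
Since $\sum_id\phi_i=0$,
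$$du+Au-u\Gamma=\sum_i\phi_i\,g_i(A_i-\Gamma_i)s_i+\sum_{i,j}\phi_j\,d\phi_i\,(u_i-u_j).$$
Also $\operatorname{dist}(u,G)\le\sum_{i,j}\phi_i\phi_j|u_i-u_j|$. The cubes have bounded overlap, so (5.1)–(5.3), (5.5) and (5.6) give
$$\|du+Au-u\Gamma\|_{L^2(Q_r)}\le Cr\|F\|_{L^2},\qquad\|\operatorname{dist}(u,G)\|_{L^2(Q_r)}\le Cr^2\|F\|_{L^2}.\tag{5.8}$$

By (5.7) and (5.8), both $\Gamma$ and $u$ are bounded in $W^{1,2}(Q_r)$ independently of $r$. Along a sequence $r\to0$, they converge weakly in $W^{1,2}_{\rm loc}(Q)$ and strongly in $L^2_{\rm loc}(Q)$. Call the limits $\Gamma_\infty$ and $g$.

By (5.8), $g$ takes values in $G$ and $dg+Ag=g\Gamma_\infty$. The statements in (5.7) pass to the limit on $Q$. Hence $g\in W^{1,2}(Q,G)$, and $A^g=\Gamma_\infty$ satisfies (1.5). ∎

**Corollary 7.** *If $n=4$, every $A\in\mathcal A(\Omega)$ is locally $W^{1,2}$ in some gauge. If $n>4$ and $f:\Omega\to\mathbb R^{n-4}$ is smooth, the same holds for the restriction of $A$ to almost every regular level set of $f$. Thus the slicing conditions of [PR1, PR2] hold for every $A\in\mathcal A$.*

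*Proof.* For $n=4$ we have $[|F_A|^2]_Q=\int_Q|F_A|^2$. This is small on small cubes, so Theorem 3 applies.

For $n>4$, take mollifications $\Gamma_k\to A$ in $L^2_{\rm loc}$ with $d\Gamma_k\to dA$ in $L^1_{\rm loc}$. By the coarea formula, a subsequence converges in the same way on almost every regular level set. The restriction of $A$ to such a set therefore has as its curvature the restriction of $F_A$. Both are locally $L^2$ on almost every level set. Now apply the four-dimensional case in charts. ∎

## 6. Regularity of stationary connections

Given Theorem 3, the argument follows the Morrey decay scheme of [MR] and [TT].

**Proof of Theorem 2.** Scale so that $B_r(x)=B_1$. Let $Q=(-b,b)^n$ with $b=1/(2\sqrt n)$, so that $Q\subset B_{1/2}$. By (P), $[|F_A|^2]_Q\le C\varepsilon_0$. By Theorem 3 we may assume that, on $Q$,
$$d^*A=0,\qquad[|\nabla A|^2+|A|^4]_Q\le C\varepsilon_0.$$
Equation (1.1) becomes
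$$\Delta A_j=f_j:=-\sum_i[A_i,\ \partial_iA_j+F_{ij}],\qquad|f|\le C|A|\,(|\nabla A|+|A|^2).\tag{6.1}$$

For $B_\rho(y)\subset Q$, let $M(\rho)=[|A|^4]_{B_\rho(y)}^{1/4}$. Hölder's inequality gives
$$[|f|^{4/3}]_{B_\rho(y)}^{3/4}\le C\sqrt{\varepsilon_0}\,M(\rho).$$
On $B_\rho(y)$ write $A=v+w$, where $v$ is the Newtonian potential of $f1_{B_\rho(y)}$ and $w$ is harmonic. By (A), $[|v|^4]_{\mathbb R^n}^{1/4}\le C\sqrt{\varepsilon_0}M(\rho)$. The mean value property then gives $|w|\le CM(\rho)/\rho$ on $B_{\rho/2}(y)$. Hence, for $0<\lambda\le\frac12$,
$$M(\lambda\rho)\le C(\sqrt{\varepsilon_0}+\lambda)M(\rho).$$

Choose $\lambda$, and then $\varepsilon_0$, so that the factor on the right is at most $\lambda^{3/4}$. Iterating gives
$$\int_{B_\rho(y)}|A|^4\le C'\rho^{n-1}$$
for small $\rho$, with $C'$ locally uniform in $y$.

Since $f\in L^{4/3}$ and $A\in W^{1,2}\cap L^4$, we may test (6.1) with $\zeta^2A$, where $\zeta$ is a cutoff. This yields
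$$\int\zeta^2|\nabla A|^2\le C\int\big(|\nabla\zeta|^2|A|^2+\zeta^2|A|^4\big).$$
Thus $\int_{B_\rho(y)}|\nabla A|^2\le C'\rho^{n-5/2}$, and so $\int_{B_\rho(y)}|f|\le C'\rho^{n-3/2}$.

Summing over dyadic annuli shows that the Newtonian potential of $f$ is locally bounded. Therefore $A\in L^\infty_{\rm loc}(Q)$, and locally $|\Delta A|\le C'(1+|\nabla A|)$. The $W^{2,p}$ and Schauder estimates applied to (6.1) now show that $A$ is smooth in $Q$. The curvature bound follows from (N) on $B_b$, with $\kappa=b/4$.

Finally, every singular point satisfies $\lim_{r\to0}\theta(x,r)\ge\varepsilon_0$. Since $|F_A|^2\in L^1$, the standard density theorem shows that the set of such points is $\mathcal H^{n-4}$-null. ∎

## 7. Minimizers do not concentrate in codimension four

Let $m=n-4\ge1$ and write $x=(y,z)\in\mathbb R^m\times\mathbb R^4$.

If energy concentrates along $\{z=0\}$, we delete a piece of the concentration and taper the cut ends to zero thickness. Scale invariance of the four-dimensional energy makes the tapering cheap. This is modelled on the dipole construction for harmonic maps [BCL].

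**Proposition 8.** *Let $A_k$ be minimizing in $Z=B_3^m\times B_3^4$. Suppose that $|F_{A_k}|^2dx$ converges weakly on $Z$ to $\Theta\,\mathcal H^m|_{\{z=0\}}$, where $0\le\Theta<\infty$. Then $\Theta=0$.*

*Proof.* Fix $0<\lambda<\frac12$ and put
$$Z'=B_2^m\times B_{4\lambda}^4,\qquad D=\{|y|<2,\ \lambda/2<|z|<4\lambda\}.$$
By Theorem 2, $D$ consists of regular points of $A_k$ for large $k$, and $\sup_D|F_{A_k}|\to0$.

**Step 1: a small gauge away from the plane.** We claim that, after gauge transformations on $Z'$,
$$\|A_k\|_{L^\infty(Z'\cap\{|z|>\lambda\})}\to0.\tag{7.1}$$

Let $D_\pm=D\cap\{\pm z_4>-|z|/2\}$. Each is a product of a ball, an interval and a spherical cap. Each is therefore diffeomorphic to a bounded convex set, by a map whose differential is bounded and has bounded inverse. By (3.2), there are gauges $g_k^\pm$ on $D_\pm$ in which $A_k$ is smooth and tends uniformly to zero.

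By (2.1), the transition maps $(g_k^+)^{-1}g_k^-$ have differentials tending uniformly to zero. The set $D_+\cap D_-$ is connected and has finite intrinsic diameter. So, after multiplying $g_k^-$ on the right by a constant, the transition map is $\exp\xi_k$ with $\xi_k\to0$ in $C^1$.

Let $\beta$ be a smooth function of $z_4/|z|$ that equals $0$ for $z_4\ge|z|/4$ and $1$ for $z_4\le-|z|/4$. Define $g_k=g_k^+\exp(\beta\xi_k)$ on $D_+\cap D_-$, and $g_k=g_k^\pm$ on the rest of $D_\pm$. Then $\sup_D|A_k^{g_k}|\to0$, and $g_k\in W^{1,2}(D,G)$ by (2.1).

Choose $\rho_k\in(\lambda/2,\lambda)$ so that the trace of $g_k$ on $\{|z|=\rho_k\}$ is $W^{1,2}$. For $|z|<\rho_k$, redefine $g_k(y,z)=g_k(y,\rho_kz/|z|)$. Since $|z|^{-2}$ is locally integrable on $\mathbb R^4$, this map lies in $W^{1,2}(Z',G)$. This proves (7.1).

**Step 2: the competitor.** Let $\chi(z)$ be a cutoff equal to $1$ for $|z|\le\lambda$ and to $0$ for $|z|\ge2\lambda$. Put $a_k=\chi A_k$, extended by zero to $B_2^m\times\mathbb R^4$, and $b_k=(1-\chi)A_k$. We have
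$$F_{\chi A}=\chi F_A+d\chi\wedge A+(\chi^2-\chi)A\wedge A,$$
and similarly for $1-\chi$. With (7.1), this gives
$$\|F_{a_k}-F_{A_k}\|_{L^2(Z')}+\|F_{b_k}\|_{L^2(Z')}+\|b_k\|_{L^\infty(Z')}\to0.\tag{7.2}$$

Choose a smooth function $t(y)\in(0,1]$ on $\{|y|>1\}$ with $|\nabla t|\le2/\lambda$, such that $t=(|y|-1)/\lambda$ near $|y|=1$ and $t=1$ for $|y|\ge1+\lambda$. The map
$$\Phi(y,z)=(y,z/t(y))$$
is a diffeomorphism of $E=\{1<|y|<2\}\times\mathbb R^4$, with Jacobian $t^{-4}$. Where $|z|/t\le2\lambda$, we have $|d\Phi|\le C/t$ with $C$ independent of $\lambda$.

Set $\tilde a_k=\Phi^*a_k$ on $E$, and $\tilde a_k=0$ for $|y|\le1$. For almost every $y$ with $1<|y|<2$, a change of variables gives
$$\int|\tilde a_k|^q\,dz\le Ct^{4-q}\int|a_k|^q\,dz\quad(q=1,2),\qquad\int|\Phi^*F_{a_k}|^2dz\le C\int|F_{a_k}|^2dz.\tag{7.3}$$
Thus $\tilde a_k\in\mathcal A(E)$.

We check that $d\tilde a_k$ has no singular part on $\{|y|=1\}$. Let $\zeta_s(y)$ vanish for $|y|\le1+s$ and equal $1$ for $|y|\ge1+2s$, with $|d\zeta_s|\le C/s$. By (7.3) with $q=1$,
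$$\int|d\zeta_s|\,|\tilde a_k|\le C(\lambda)\,s^2\|a_k\|_{L^1}\to0\qquad(s\to0).$$
Passing to the limit in $d(\zeta_s\tilde a_k)$ shows that $\tilde a_k\in\mathcal A(Z')$, with curvature $1_E\Phi^*F_{a_k}$.

Let $A_k'=\tilde a_k+b_k$. It agrees with $A_k$ outside the compact set
$$K=\{|y|\le1+\lambda,\ |z|\le2\lambda\}\subset Z'.$$
Its curvature is
$$F_{A_k'}=F_{\tilde a_k}+F_{b_k}+\tilde a_k\wedge b_k+b_k\wedge\tilde a_k.$$
Where both $\tilde a_k$ and $b_k$ are nonzero, we have $\lambda<|z|\le|z|/t\le2\lambda$, and hence $t>\frac12$. By (7.1), the two cross terms therefore tend uniformly to zero. In particular $A_k'\in\mathcal A(Z')$.

**Step 3: comparison.** Minimality, (7.2) and (7.3) give
$$\int_K|F_{A_k}|^2\le\int_K|F_{A_k'}|^2\le C\int_{K\cap\{|y|\ge1\}}|F_{A_k}|^2+o(1),$$
with $C$ independent of $\lambda$. Letting $k\to\infty$ yields
$$\Theta(1+\lambda)^m\le C\Theta\big((1+\lambda)^m-1\big).$$
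For small $\lambda$, this forces $\Theta=0$. ∎

## 8. The singular set of a minimizer

The next argument is in the spirit of the blow-up analysis of Lin [Li] and Tian [Ti].

**Proposition 9.** *Let $n\ge5$. For every $\Lambda$ there is $\delta=\delta(n,G,\Lambda)>0$ with the following property. Suppose $A$ is minimizing in $B_{3s}(x)$, $\theta(x,3s)\le\Lambda$, and $A$ is $(n-4,\delta)$-symmetric in $B_s(x)$. Then $\theta(x,s/2)\le\varepsilon_0$.*

*Proof.* Suppose not. After rescaling, there are minimizing connections $A_k$ on $B_3$, of bounded energy, that are $(m,\delta_k)$-symmetric in $B_1$ with $\delta_k\to0$ and satisfy $\theta(0,\frac12)>\varepsilon_0$. Write $F_k=F_{A_k}$.

Pass to a subsequence along which $|F_k|^2dx\rightharpoonup\mu$ and the points $x_{k,0},\dots,x_{k,m}$ of Definition 5 converge to points $x_0,\dots,x_m$. The limits span an affine $m$-plane $P$ that meets $\overline{B_{1/10}}$.

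Use (P) outside $B_{2\delta_k}(x_{k,j})$ and the energy bound inside it. This gives
$$\int_{B_2(x_{k,j})}|\iota_{x-x_{k,j}}F_k|^2\,dx\le C\delta_k+C\Lambda\delta_k^2.$$
Hence $\iota_{x-x_j}F_k\to0$ in $L^2(B_{3/2})$ for each $j$.

Choose orthonormal coordinates $(y,z)$ centred at a point of $P\cap\overline{B_{1/10}}$, with $P=\{z=0\}$. The cylinder $Z=\{|y|<0.9,\ |z|<0.9\}$ lies in the original ball $B_{3/2}$ and contains the original $\overline{B_{1/2}}$. Taking linear combinations of the fields $x-x_j$, we find that
$$\iota_vF_k\to0\quad(v\in\mathbb R^m\times\{0\}),\qquad\iota_{(0,z)}F_k\to0\qquad\text{in }L^2(Z).\tag{8.1}$$

Let $\varphi\in C_c^\infty(Z)$. Taking $X=\varphi v$ in (1.2) and using (8.1) gives
$$\int\partial_v\varphi\,d\mu=0\qquad(v\in\mathbb R^m\times\{0\}).\tag{8.2}$$
Taking $X=\varphi\cdot(0,z)$ gives
$$\int(4\varphi+z\cdot\nabla_z\varphi)|F_k|^2=4\int\varphi\sum_{i>m}|\iota_{e_i}F_k|^2+4\int\langle\iota_{\nabla\varphi}F_k,\iota_{(0,z)}F_k\rangle.$$
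Since $|F_k|^2=\sum_i|\iota_{e_i}F_k|^2$, (8.1) shows that the right side tends to $4\int\varphi\,d\mu$. Thus
$$\int z\cdot\nabla_z\varphi\,d\mu=0.$$

Take $\varphi=\alpha(y)\beta(|z|)$ with $\alpha\ge0$, and with $\beta$ nonincreasing and constant near zero. The integrand then has one sign, so $\mu$ vanishes on $Z\setminus P$. By (8.2), $\mu=\Theta\,\mathcal H^m|_P$ on $Z$ for a constant $\Theta$.

Proposition 8, rescaled, gives $\Theta=0$. Hence $\int_{B_{1/2}}|F_k|^2\to0$, a contradiction. ∎

**Proof of Theorem 1(b).** By scaling and covering, it suffices to treat $\Omega=B_{16}$ with energy at most $\Lambda$. By (P), $\theta(x,3s)\le\theta(x,3)\le\Lambda$ for $x\in B_1$ and $s\le1$. Let $\delta$ be given by Proposition 9.

Let $0<\rho<1$ and $x\in B_1\setminus S^{n-5}_{\delta,\rho}$. Then $A$ is $(n-4,\delta)$-symmetric in $B_s(x)$ for some $s\in[\rho,1]$. By (P) and Proposition 9,
$$\theta(x,\rho/2)\le\theta(x,s/2)\le\varepsilon_0.$$
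By Theorem 2, the ball $B_{\kappa\rho/2}(x)$ consists of regular points, and $|F_A(x)|\le C\rho^{-2}$.

It follows that $\operatorname{Sing}A\cap B_1\subset S^{n-5}_\delta$. By (W), this set is $(n-5)$-rectifiable and has finite $\mathcal H^{n-5}$ measure.

It also follows that, for a suitable $C_1=C_1(n,G)$, the set in (1.4) lies in $S^{n-5}_{\delta,C_1r}$ whenever $C_1r<1$. The volume estimate in (W) gives (1.4) in that case. For $C_1r\ge1$ the estimate is trivial. ∎

**Remark 10 (no bubbling).** By (1.4), any sequence of minimizing connections with bounded energy has locally equi-integrable energy densities.

**Remark 11 (sharpness).** Petrache [Pe] showed that the radial pullback to $B^5$ of the standard $SU(2)$ instanton on $S^4$ minimizes energy in the Petrache–Rivière class. By Corollary 7, it is minimizing in our sense. Its pullback to $B^5\times B^{n-5}$ is also minimizing, because any competitor restricts to a competitor on almost every five-dimensional slice. The curvature has norm $c|x'|^{-2}$, where $x'\in B^5$ and $c>0$. So the singular set has dimension exactly $n-5$, and the curvature is not in $L^{5/2}_{\rm loc}$.

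## References

- [Ad] D. R. Adams, *A note on Riesz potentials*, Duke Math. J. 42 (1975).
- [BCL] H. Brezis, J.-M. Coron, E. Lieb, *Harmonic maps with defects*, Comm. Math. Phys. 107 (1986).
- [CG] G.-Q. Chen, T. Giron, *Weak continuity of curvature for connections in $L^p$*, arXiv:2108.13529.
- [CR] R. Caniato, T. Rivière, *Coulomb gauges and regularity for stationary weak Yang–Mills connections in supercritical dimension*, arXiv:2411.19910.
- [Li] F.-H. Lin, *Gradient estimates and blow-up analysis for stationary harmonic maps*, Ann. of Math. 149 (1999).
- [Ma] A. Marini, *Dirichlet and Neumann boundary value problems for Yang–Mills connections*, Comm. Pure Appl. Math. 45 (1992).
- [MR] Y. Meyer, T. Rivière, *A partial regularity result for a class of stationary Yang–Mills fields in high dimension*, Rev. Mat. Iberoamericana 19 (2003).
- [Na] H. Nakajima, *Compactness of the moduli space of Yang–Mills connections in higher dimensions*, J. Math. Soc. Japan 40 (1988).
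- [NV] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).
- [Pe] M. Petrache, *A singular radial connection over $\mathbb B^5$ minimizing the Yang–Mills energy*, Calc. Var. PDE 54 (2015); arXiv:1306.6763.
- [Pr] P. Price, *A monotonicity formula for Yang–Mills fields*, Manuscripta Math. 43 (1983).
- [PR1] M. Petrache, T. Rivière, *The resolution of the Yang–Mills Plateau problem in super-critical dimensions*, Adv. Math. 316 (2017).
- [PR2] M. Petrache, T. Rivière, *The space of weak connections in high dimensions*, arXiv:1812.04432.
- [Se] S. Sedlacek, *A direct method for minimizing the Yang–Mills functional over 4-manifolds*, Comm. Math. Phys. 86 (1982).
- [Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).
- [TT] T. Tao, G. Tian, *A singularity removal theorem for Yang–Mills fields in higher dimensions*, J. Amer. Math. Soc. 17 (2004).
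- [Uh] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
- [Wa] Y. Wang, *Quantitative stratification of stationary connections*, J. Reine Angew. Math. 775 (2021); arXiv:1610.00351.
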